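\documentclass[final,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{remark}
  \newtheorem{rem}{Remark}
\theoremstyle{plain}
  \newtheorem{lem}{Lemma}
  \newtheorem{thm}{Theorem}

\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bGa}{\boldsymbol{\Gamma}}
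\newcommand{\vv}{\mathsf{v}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\abr}[1]{\langle#1\rangle}

\title[DIFFUSION OF LONG WAVES IN A RANDOM MEDIUM]
      {RADIATIVE TRANSFER AND DIFFUSION FOR LONG WAVES
       IN A RANDOM MEDIUM OF ARBITRARY CONTRAST}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the wave equation $\partial_t^2u=\Div A(\e^{-1}x)\nabla u$ on
$\R^d$, $d\ge2$, where the uniformly elliptic field $A$ is made of
independent, identically distributed cells. The contrast is arbitrary
and no smoothness is assumed. We show that, up to times
$\e^{-d-\kappa}$ with some $\kappa>0$, the energy density is
self-averaging and obeys a radiative transfer equation, with an error
that is a power of $\e$. The collision kernel is expressed through the
homogenization correctors. Under a non-degeneracy condition, which holds
for every non-constant scalar checkerboard, the energy spreads
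diffusively at all times $t$ with $\e^{-d}\ll t\le\e^{-d-\kappa}$, and
we find the diffusion matrix. We also show that few eigenfunctions can
be localized on the scale of the mean free path.
\end{abstract}

\maketitle

\section{Introduction}

Homogenization of the wave equation concerns waves that are much longer
than the size $\e$ of the inhomogeneities of the medium. On bounded time
intervals such a wave is close to a solution of an equation with
constant coefficients~\cite{BFM}. In a periodic medium this remains true
up to times $\e^{-m}$ with any $m$, once dispersive terms are added to
the effective equation. For random media with short-range correlations,
\textsc{Benoit} and \textsc{Gloria}~\cite{BG}, and later
\textsc{Duerinckx}, \textsc{Gloria} and \textsc{Ruf}~\cite{DGR},
justified such a description up to times of order at most $\e^{-d/2}$;
for $d=1$ see also~\cite{SS}. In these regimes the energy travels
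ballistically.

Physics predicts a different behavior at later times (see \cite{Sh},
\cite{RPK}). By Rayleigh's law, a wave should be scattered about once in
time $\e^{-d}$. On this scale its energy should obey a radiative
transfer equation, and after many collisions it should diffuse.
\textsc{Duerinckx} and \textsc{Gloria}~\cite[Section~1.3]{DG} point out
that no form of diffusive transport has been established for low-energy
waves, and they record this as an open problem. We solve it here for
media made of independent cells.

Let $\cA^\e=-\Div A(\e^{-1}x)\nabla$, and let $\cE^\e(t,x)$ be the
energy density of the solution of $\partial_t^2u+\cA^\e u=0$ with
$u(0)=0$ and $\partial_tu(0)=f$. We prove that, for some $\kappa>0$, for
$f$ in a dense class and for all $T,|k|\le\e^{-\kappa}$,
\begin{equation}\label{i:1}
\E\Bigl|\int e^{i\e^dk\cdot x}\cE^\e(\e^{-d}T,x)\,dx
 -\int\bigl(e^{T(\cL+ik\cdot\vv)}1\bigr)|\hat f|^2\,d\xi\Bigr|
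 \le C\e^{\kappa}.
\end{equation}
Here $\vv$ is the effective group velocity and $\cL$ is a collision
operator. As $T$ is allowed to grow, we can deduce that
\begin{equation}\label{i:2}
\int e^{i\e^dT^{-1/2}k\cdot x}\cE^\e(\e^{-d}T,x)\,dx
 \longrightarrow\int e^{-k\cdot\DD(\xi)k}|\hat f(\xi)|^2\,d\xi
\end{equation}
in the mean when $1\ll T\le\e^{-\kappa}$, provided that the scattering
rate does not vanish. The matrix $\DD(\xi)$ is explicit, positive
definite and homogeneous of degree $-d-1$. A consequence for
eigenfunctions is given as well (see
Theorems~\ref{t:kin}--\ref{t:eig}).

Results of this type are known for weakly perturbed operators. The
kinetic limit was obtained by \textsc{Erd\H{o}s} and
\textsc{Yau}~\cite{EY} for the Schr\"odinger equation, and by
\textsc{Lukkarinen} and \textsc{Spohn}~\cite{LS} for lattice waves with
weakly random masses. Diffusion beyond the kinetic time was proved for
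the Schr\"odinger equation in \cite{ESY} and~\cite{H}. A much shorter
argument, which covers $d=2$ and involves an average in time, was found
by \textsc{Black}, \textsc{Drogin} and
\textsc{Hern\'andez}~\cite{BDH}. All these works rely on a small
coupling constant. In our problem the fluctuations of $A$ are of order
one and stand in the principal part of the operator. The scattering is
weak only because the wave is long.

Our starting point is the paper~\cite{Se} by \textsc{Senik} on periodic
elliptic operators. There, spectral perturbation theory is replaced by
exact resolvent identities. They contain a cut-off to low frequencies
and the correctors of both the operator and its adjoint, and their terms
are estimated by energy methods. No Bloch eigenvalues are needed, and
this allows us to carry the idea over to random media and to spectral
parameters near the spectrum. We write
\[
(\cA^\e-z)^{-1}=\cR(z)+\cK(z)\bigl(1-W(z)\bigr)^{-1}\cK(\bar z)^*,
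\]
where $\cR$ and the corrector $\cK$ come from a coercive problem and $W$
acts on low frequencies only. (The construction is also related to the
smooth Feshbach map~\cite{BCFS}.) The correctors absorb the contrast:
the fluctuations of $W$ are of order $\e^{d/2}$, and each cell
contributes a dipole to them.

Thus $1-W$ is a weakly disordered operator, and we treat it by the
strategy of~\cite{BDH}. Restriction estimates for the random resolvent
yield concentration of its kernel, and concentration closes the
equations for averages of one and two resolvents. The square-root
cancellation in the first step goes back to \cite{SSW} and~\cite{Bo},
and the use of an equation for two resolvents to~\cite{EKYY}. Our $W$ is
a non-linear function of the medium, so Gaussian calculus has to be
replaced by martingale arguments. We also let the two spectral
parameters differ, which removes the average in time.

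Section~\ref{s:def} describes the medium, lists the known results that
we use and defines the collision operator. The theorems are stated in
Section~\ref{s:main}. In Section~\ref{s:low} we pass to the
low-frequency problem and give the proofs.

\section{Basic definitions and statement of the problem}\label{s:def}

\subsection{Preliminaries}

Throughout, $d\ge2$. We write $\|\cdot\|_p$ for the norm in $L_p(\R^d)$
and $\|\cdot\|_{p\to q}$ for operator norms, with
$\|\cdot\|=\|\cdot\|_{2\to2}$. The inner product $(\cdot,\cdot)$ of
$L_2(\R^d)$ is linear in its first argument, and the product
$\xi\cdot\xi'$ is bilinear. Further, $\hat f$ is the unitary Fourier
transform, $D=-i\nabla$, $\abr x=(1+|x|^2)^{1/2}$, and $B_r(x)$ is a
ball, with $B_r=B_r(0)$. An operator and its kernel are denoted by the
same letter. For a random variable, $\|Y\|_{q,\Omega}=(\E|Y|^q)^{1/q}$.

Let $\omega=(\omega_n)_{n\in\Z^d}$ be independent, identically
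distributed random elements, and let $\omega'$ be an independent copy
of $\omega$. If $Y=Y(\omega)$, then $Y^{(n)}$ is obtained by replacing
$\omega_n$ with $\omega_n'$. We order $\Z^d$ lexicographically, denote
by $\E_n$ the conditional expectation given $(\omega_l)_{l\le n}$, and
put
\[
\partial_nY=Y-Y^{(n)},\qquad\Delta_nY=\E_n\partial_nY.
\]
The $\Delta_nY$ are martingale differences, and $\Delta_nY$ has zero
mean in $\omega_n$. For square integrable $Y$,
\begin{equation}\label{e:mart}
Y-\E Y=\sum_n\Delta_nY,\qquad\Var Y\le\sum_n\E|\partial_nY|^2.
\end{equation}
Indeed, the first sum telescopes if $Y$ depends on finitely many
$\omega_n$, and the general case follows by orthogonality and density.

We shall need two classical inequalities. The first is a consequence of
the non-commutative Burkholder--Gundy inequality~\cite{PX}. If $(d_j)$
is a finite martingale difference sequence of Hilbert--Schmidt operators
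and $m$ is a positive integer, then
\begin{equation}\label{e:PX}
\E\Bigl\|\sum_jd_j\Bigr\|^{2m}\le C_m\,\E\Tr\Bigl[
 \Bigl(\sum_jd_j^*d_j\Bigr)^m+\Bigl(\sum_jd_jd_j^*\Bigr)^m\Bigr].
\end{equation}
(For matrices the constant is independent of their size, and one passes
to operators by compression.) The second is the Stein--Tomas
theorem~\cite[Chapter~IX]{St}. If $\Sigma$ is a smooth compact
hypersurface with non-vanishing Gaussian curvature, then
\begin{equation}\label{e:ST}
\Bigl\|\int_\Sigma e^{ix\cdot\xi}h(\xi)\,dS(\xi)\Bigr\|_p
 \le C\|h\|_{L_2(\Sigma)}
\end{equation}
for $p\ge2(d+1)/(d-1)$, and in particular for $p=6$. The constant is
uniform under smooth small perturbations of $\Sigma$.

\subsection{Statement of the problem}

Let $\square=[0,1)^d$. We assume that
\[
A(x)=a(\omega_n,x-n),\qquad x\in n+\square,
\]
where $a$ is a measurable function whose values are real symmetric
matrices satisfying $I\le a\le\Lambda I$. The number $\Lambda$ is
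arbitrary. For $\e\in(0,1]$ we put $A^\e(x)=A(\e^{-1}x)$, and similarly
for other fields. Let $\cA^\e=-\Div A^\e\nabla$ be the corresponding
self-adjoint operator on $L_2(\R^d)$. Given a real, non-random
$f\in L_2(\R^d)$, let $u$ solve
\[
\partial_t^2u+\cA^\e u=0,\qquad u(0)=0,\qquad\partial_tu(0)=f.
\]
We want to describe the energy density
\[
\cE^\e(t,x)=|\partial_tu|^2+\nabla u\cdot A^\e\nabla u
\]
at times of order $\e^{-d}$ and beyond. Its integral equals
$\|f\|_2^2$.

\subsection{Effective operator}

Let $N=(N_1,\dots,N_d)$ be the usual correctors and $\Psi$ the matrix
with columns $e_j+\nabla N_j$. Thus $\Psi$ is $\Z^d$-stationary,
$\E\int_\square\Psi=I$, and the columns of $A\Psi$ are divergence free.
The effective matrix $A^0=\E\int_\square A\Psi$ is symmetric, and
$I\le A^0\le\Lambda I$. We put
\[
\cA^0=-\Div A^0\nabla,\qquad\nu_0(\xi)=(\xi\cdot A^0\xi)^{1/2},
 \qquad\vv(\xi)=\nabla\nu_0(\xi).
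\]

Only two results of quantitative homogenization will be used. Both are
taken from~\cite{AKM}, whose hypotheses hold for $A(lx)$ with an integer
$l>\sqrt d$. Write
$\osc_rv=r^{-1}\min_t(\fint_{B_r}|v-t|^2)^{1/2}$.

\smallskip
(H1) \cite[Theorem~3.3]{AKM} There is a random variable
$\mathcal X\ge1$ with finite moments of all orders such that
$\osc_rv\le C\osc_Rv$ whenever $\Div A\nabla v=0$ in $B_R$ and
$\mathcal X\le r\le R$.

\smallskip
(H2) \cite[Chapter~4]{AKM} For every ball $B$ of radius $1$ and every
$q<\infty$,
\[
\Bigl\|\,\bigl\|\e N^\e-{\textstyle\fint_B}\e N^\e\bigr\|_{L_2(B)}
 +\|A^\e\Psi^\e-A^0\|_{H^{-1}(B)}\Bigr\|_{q,\Omega}\le C_q\e^{1/2}.
\]
The rate proved in \cite{AKM} is better, but this one is enough.

\smallskip
Let $x_n=\e n$ and $\square_n=\e(n+\square)$, and put
$[v]_n=(\fint_{\square_n}|v|^2)^{1/2}$.

\begin{lem}\label{l:lip}
There is a stationary family $X_n\ge1$, independent of $\e$ and with
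finite moments of all orders, such that for $\e\le d^{-1/2}$ we have
$[\Psi^\e]_n\le X_n$ and, for every $v\in H^1(B_1(x_n))$,
\[
[\nabla v]_n\le X_n\bigl(\|\nabla v\|_{L_2(B_1(x_n))}
 +\|\cA^\e v\|_{L_\infty(B_1(x_n))}\bigr).
\]
\end{lem}

\begin{proof}
Take $n=0$ and $X_0=C\mathcal X^{d/2}$ with large $C$. By (H1) and the
inequalities of Caccioppoli and Poincar\'e,
\begin{equation}\label{e:harm}
[\nabla v]_0\le C\mathcal X^{d/2}
 \Bigl(\fint_{B_r}|\nabla v|^2\Bigr)^{1/2}
\end{equation}
if $\cA^\e v=0$ in $B_r$ and $r\ge\sqrt d\,\e$. By (H2), $\osc_RN\to0$
almost surely along a sequence of radii. Applying (H1) to $x_j+N_j$ and
letting $R\to\infty$, we get the bound for $\Psi^\e$.

For general $v$, let $r_j=2^{-j}$, and let $l$ be the last index with
$r_l\ge\sqrt d\,\e$. Let $v_j\in H_0^1(B_{r_j})$ solve
$\cA^\e v_j=\cA^\e v$. Then
$(\fint_{B_{r_j}}|\nabla v_j|^2)^{1/2}
\le Cr_j\|\cA^\e v\|_{L_\infty(B_1)}$. In the decomposition
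$v=(v-v_0)+\sum_{j<l}(v_j-v_{j+1})+v_l$, the last term is estimated
directly and the others by~\eqref{e:harm}. The resulting series is
geometric.
\end{proof}

\subsection{Collision operator}

The response of the medium to a change in one cell is described by the
matrices
\[
P_n=\int_{n+\square}(\Psi^{(n)})^{\mathsf T}(A-A^{(n)})\Psi\,dx,
 \qquad\hat P_n=\E_nP_n.
\]
By Lemma~\ref{l:lip}, they have finite moments of all orders.

\begin{lem}\label{l:P}
The matrix $P_0$ is symmetric. For $\xi\in\R^d$,
\[
\xi\cdot P_0\xi\ge\int_\square\Psi\xi\cdot(A-A^{(0)})\Psi\xi,\qquad
\|\Psi^{(0)}\xi\|_{L_2(\square)}\le\Lambda\|\Psi\xi\|_{L_2(\square)}.
\]
\end{lem}

\begin{proof}
Let $\tau_\xi$, with $\nabla\tau_\xi\in L_2(\R^d)$, solve
$\Div A^{(0)}\nabla\tau_\xi=\Div(A-A^{(0)})\Psi\xi$. The function
$(N^{(0)}-N)\cdot\xi-\tau_\xi$ is $A^{(0)}$-harmonic on $\R^d$. By (H2)
and Poincar\'e's inequality, its $\osc_R$ tends to zero along a
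sequence, so it is constant by (H1). Hence
$\Psi^{(0)}\xi=\Psi\xi+\nabla\tau_\xi$. The second inequality now
follows from the energy estimate for $\tau_\xi$. The other assertions
follow from
\[
\xi'\cdot P_0\xi=\int_\square\Psi\xi'\cdot(A-A^{(0)})\Psi\xi
 +\int_{\R^d}\nabla\tau_{\xi'}\cdot A^{(0)}\nabla\tau_\xi.\qedhere
\]
\end{proof}

We define
\[
Q(\xi,\xi')=\E(\xi'\cdot\hat P_0\xi)^2.
\]
This polynomial is non-negative, symmetric, and even in each variable.
Tensors of the same kind govern the fluctuations in elliptic
homogenization \cite{MO}, \cite{DGO}.

For $\nu>0$, let $\Sigma_\nu=\{\xi\colon\nu_0(\xi)=\nu\}$, equipped with
the measure $d\sigma_\nu=|2A^0\xi|^{-1}dS$, so that
$d\xi=2\nu\,d\sigma_\nu\,d\nu$. For $\xi\in\Sigma_\nu$ we put
\begin{align*}
\cL\varphi(\xi)&=\frac{\pi}{(2\pi)^d\nu}\int_{\Sigma_\nu}Q(\xi,\xi')
 \bigl(\varphi(\xi')-\varphi(\xi)\bigr)\,d\sigma_\nu(\xi'),\\
\gamma(\xi)&=\frac{\pi}{(2\pi)^d\nu}\int_{\Sigma_\nu}Q(\xi,\xi')\,
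 d\sigma_\nu(\xi')
 =\frac{\pi|B_1|\nu^{d-1}}{2(2\pi)^d\sqrt{\det A^0}}\,
 \E|(A^0)^{-1/2}\hat P_0\xi|^2.
\end{align*}
The operator $\cL$ generates a Markov jump process on each $\Sigma_\nu$,
with jump rate $\gamma$. Hence $\cL+ik\cdot\vv$ generates a contraction
semigroup on $C(\Sigma_\nu)$ for every $k\in\R^d$. The function
\[
h^0(T,k)=\int\bigl(e^{T(\cL+ik\cdot\vv)}1\bigr)(\xi)\,
 |\hat f(\xi)|^2\,d\xi
\]
equals $\iint e^{ik\cdot X}\mathcal W(T,dX,d\xi)$, where the measure
$\mathcal W$ solves the radiative transfer equation
\[
\partial_T\mathcal W+\vv\cdot\nabla_X\mathcal W=\cL\mathcal W
\]
and is initially concentrated at $X=0$, with density $|\hat f|^2$
in $\xi$.

We call the medium \emph{non-degenerate} if $\gamma(\xi)>0$ for all
$\xi\ne0$. In this case we define the diffusion matrix by
\[
\DD(\xi)=\fint_{\Sigma_\nu}\frac{\vv\otimes\vv}{\gamma}\,d\sigma_\nu,
 \qquad\nu=\nu_0(\xi).
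\]
It is $\nu^{-d-1}$ times a fixed positive definite matrix.

\subsection{An example}

Let $A=\omega_nI$ on $n+\square$, where $\omega_n\in[1,\Lambda]$ is not
almost surely constant. This medium is non-degenerate. To see this, note
that exchanging $\omega_0$ and $\omega_0'$ turns $P_0$ into
$-P_0^{\mathsf T}=-P_0$. By this symmetry and the two inequalities of
Lemma~\ref{l:P},
\begin{align*}
\E[\omega_0\,\xi\cdot\hat P_0\xi]
 &=\E[(\omega_0-\omega_0')_+\,\xi\cdot P_0\xi]
 \ge\E\Bigl[(\omega_0-\omega_0')_+^2\int_\square|\Psi\xi|^2\Bigr]\\
 &\ge\frac1{1+\Lambda^2}\,
 \E\Bigl[(\omega_0-\omega_0')^2\int_\square|\Psi\xi|^2\Bigr]
 \ge\frac{\Var\omega_0}{1+\Lambda^2}\,|\xi|^2.
\end{align*}
Therefore $\E|\hat P_0\xi|^2>0$ for $\xi\ne0$.

\section{Main results}\label{s:main}

Put
\[
h^\e(T,k)=\int e^{i\e^dk\cdot x}\cE^\e(\e^{-d}T,x)\,dx.
\]

\begin{thm}\label{t:kin}
There is a $\kappa>0$, depending only on $d$, with the following
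property. If $f$ is real and
$\hat f\in C_0^\infty(\R^d\setminus\{0\})$, then
\[
\E|h^\e(T,k)-h^0(T,k)|\le C\e^\kappa
\]
for all $\e\in(0,1]$, $0\le T\le\e^{-\kappa}$ and $|k|\le\e^{-\kappa}$.
The constant depends only on $d$, $\Lambda$ and $f$.
\end{thm}

\begin{thm}\label{t:diff}
Let the medium be non-degenerate and let $f\in L_2(\R^d)$ be real.
Suppose that $\e\to0$ and $T\to\infty$ with $T\le\e^{-\kappa}$. Then,
for every bounded continuous function $\varphi$,
\[
\int\varphi(\e^dT^{-1/2}x)\,\cE^\e(\e^{-d}T,x)\,dx\longrightarrow
 \iint\varphi(X)\,\frac{e^{-X\cdot\DD(\xi)^{-1}X/4}}
 {\sqrt{\det4\pi\DD(\xi)}}\,|\hat f(\xi)|^2\,dX\,d\xi
\]
in $L_1(\Omega)$.
\end{thm}

\begin{thm}\label{t:eig}
Let the medium be non-degenerate and let $\vartheta\in(0,1)$. Suppose
that $\e\to0$ and $r\to\infty$ with $r=o(\e^{-d-\kappa/2})$. Then there
is a random variable $\mathfrak N$ with $\E\mathfrak N=o(r^d)$ which
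bounds the size of every orthonormal system of eigenfunctions $\psi$ of
$\cA^\e$ that have eigenvalues in $[0,1]$ and satisfy
$\|\psi\|_{L_2(B_r)}\ge\vartheta$.
\end{thm}

\begin{rem}
In Theorems~\ref{t:kin} and~\ref{t:diff} the energy density is averaged
neither over time nor over the medium. The exponent $\kappa$ is small,
and we do not try to optimize it. Nothing is claimed about times beyond
$\e^{-d-\kappa}$.
\end{rem}

\begin{rem}
The phase space volume corresponding to $B_r$ and the energies in
$[0,1]$ is of order $r^d$. So Theorem~\ref{t:eig} says that localized
states fill a vanishing part of it. For the unscaled operator $\cA^1$ at
energies below $E=\e^2$, the radii covered are
$o(E^{-(d+1)/2-\kappa/4})$, which goes beyond the mean free path
$E^{-(d+1)/2}$. The lower bound for the width of eigenfunctions
in~\cite{DG} is about $E^{-(d+2)/4}$. That bound, unlike ours, applies
to every eigenfunction.
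\end{rem}

\section{Problem at low frequencies}\label{s:low}

We restate Theorem~\ref{t:kin} in terms of resolvents, and then express
the resolvents through an operator that acts on a bounded set of
frequencies.

\subsection{Resolvent form of the problem}

Fix $f$ as in Theorem~\ref{t:kin} and a compact interval
$J\subset(0,\infty)$ whose interior contains
$\nu_0(\operatorname{supp}\hat f)$. Let $\kappa\le1/8$, let $\e$ be
small, and put
\[
\alpha=\e^d,\qquad M=\e^{-2\kappa}.
\]
The following conventions are in force from now on. The letters $a$ and
$c$ denote positive exponents that depend only on $d$, and $m$ is an
arbitrarily large integer. Constants implied by $\lesssim$ may depend on
$d$, $\Lambda$, $f$, $\kappa$, $m$ and the order of a moment. We write
$Y\prec y$ if $\|Y\|_{q,\Omega}\lesssim M^ay$ for all $q<\infty$. A
quantity is \emph{negligible} if all its moments are $O(\e^m)$ for
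every $m$. Finally, $\delta$ stands for a quantity of the form
$M^a\e^c$. The exponents in $\delta$ change finitely many times, and we
take $\kappa$ so small that each $\delta$ is a positive power of $\e$.

Let $\nu\in J$, $\Re\mu=M^{-1}$, $|\mu|\le M$ and $|k|\le M$. Put
\begin{equation}\label{e:par}
\zeta_1=\nu+\tfrac i2\alpha\mu,\qquad
\zeta_2=\nu+\tfrac i2\alpha\bar\mu,\qquad
z_j=\zeta_j^2,\qquad p=\alpha k.
\end{equation}
Then $\Im z_j$ is comparable to $\alpha/M$, and
\begin{equation}\label{e:zz}
z_1-\bar z_2=2i\nu\alpha\mu,\qquad|z_j-\nu^2|+|p|\lesssim M\alpha.
\end{equation}
We write $G(z)=(\cA^\e-z)^{-1}$ and $U_j=G(z_j)f$.

\begin{thm}\label{t:res}
Uniformly in $\nu$, $\mu$ and $k$ we have
$\|U_j\|_2^2\prec\alpha^{-1}$ and
\[
\E\Bigl|\alpha(e^{ip\cdot x}U_1,U_2)-\frac\pi\nu\int_{\Sigma_\nu}
 \bigl((\mu-ik\cdot\vv-\cL)^{-1}1\bigr)|\hat f|^2\,d\sigma_\nu\Bigr|
 \lesssim\delta.
\]
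\end{thm}

\subsection{The resolvent identity}

Let $\rho=2\max J$. Then $\Sigma_\nu$ and the support of $\hat f$ lie in
the closure of $B_{\rho/2}$. Choose a radial
$s\in C_0^\infty(B_{2\rho})$ with $0\le s\le\rho$ and $s=\rho$ on
$B_\rho$, and let $S=s(D)$. For $|z|\le\rho^2/2$,
\begin{equation}\label{e:coer}
\Re\bigl((\cA^\e+S^2-z)v,v\bigr)
 \ge\tfrac14\bigl(\|\nabla v\|_2^2+\rho^2\|v\|_2^2\bigr).
\end{equation}
For such $z$ we can therefore define
\[
\cR(z)=(\cA^\e+S^2-z)^{-1},\qquad\cK(z)=\cR(z)S,\qquad W(z)=S\cR(z)S.
\]
If $z$ is not real, we also put $\Gamma(z)=SG(z)S$ and
$\cG(z)=1+\Gamma(z)$. From $G-\cR=\cR S^2G=GS^2\cR$ we obtain the
identities
\begin{equation}\label{e:id}
\cG=(1-W)^{-1},\qquad GS=\cK\cG,\qquad
G(z)=\cR(z)+\cK(z)\cG(z)\cK(\bar z)^*.
\end{equation}

Let $s_y=S(\cdot,y)$, and let $K_y=\cR s_y$ be the kernel of $\cK$. The
effective counterpart of $\cK$ is $\beta_z(D)$, where
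\[
\beta_z=\frac{s}{\nu_0^2+s^2-z}.
\]
Its kernel $K_y^0=K_0^0(\cdot-y)$ is a Schwartz function.

\begin{lem}\label{l:K}
Let $|z|\le\rho^2/2$. Then, for all $y$, $n$ and $q<\infty$,
\begin{gather}
\|\abr{\cdot-y}^mK_y\|_{H^1}\lesssim1,\qquad
 [\nabla K_y]_n\lesssim X_n\abr{x_n-y}^{-m},\label{e:K1}\\
\bigl\|\,\|\abr{\cdot-y}^m(K_y-K_y^0)\|_2\bigr\|_{q,\Omega}
 \lesssim\e^{1/4},\label{e:K2}\\
\bigl\|[\nabla K_y-\Psi^\e\nabla K_y^0(x_n)]_n\bigr\|_{8,\Omega}
 \lesssim\e^c\abr{x_n-y}^{-m}.\label{e:K3}
\end{gather}
If $\eta=|\Im z|>0$, then also
\begin{equation}\label{e:CT}
|\Gamma(x,y)|\lesssim\eta^{-1}\abr{\eta(x-y)}^{-m}.
\end{equation}
\end{lem}

\begin{proof}
Conjugate $\cA^\e+S^2-z$ by the weight $(1+t|x-y|)^m$, truncated at a
large height. Its form changes by $O(t)\|v\|_{H^1}^2$; for $S^2$ this
follows from Schur's test. For small $t$ the change is absorbed
by~\eqref{e:coer}, and we get the first bound in~\eqref{e:K1}. The same
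argument with the weight $(1+t\eta|x-y|)^m$ and the inequality
$|((\cA^\e-z)v,v)|\gtrsim\eta\|v\|_{H^1}^2$ gives~\eqref{e:CT}.

It follows that $(\cA^\e-z)K_y=s_y-S^2K_y=O(\abr{x-y}^{-m})$. By Kato's
inequality and the De~Giorgi--Moser bound for subsolutions, $|K_y|$
obeys the same pointwise estimate, and hence so does $\cA^\e K_y$. Now
Lemma~\ref{l:lip} gives the second bound in~\eqref{e:K1}. Both bounds
hold for $\nabla_yK_y=\cR\nabla_ys_y$ as well.

Next, use a partition of unity to write $K_y^0=\sum_jv_j$, where $v_j$
is supported in a unit ball $B^j$ and $\sum_j\|v_j\|_{C^3}\lesssim1$.
Let $N^{\e,j}=\e N^\e-\fint_{B^j}\e N^\e$ and
$\tilde v_j=v_j+N^{\e,j}\cdot\nabla v_j$. Since the columns of $A\Psi$
are divergence free,
\begin{align*}
\nabla\tilde v_j&=\Psi^\e\nabla v_j+(\nabla^2v_j)N^{\e,j},\\
\cA^\e\tilde v_j-\cA^0v_j&=-(A^\e\Psi^\e-A^0):\nabla^2v_j
 -\Div\bigl(A^\e(\nabla^2v_j)N^{\e,j}\bigr).
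\end{align*}
By (H2), the $H^{-1}$-norm of $(\cA^\e+S^2-z)\sum_j\tilde v_j-s_y$ is
$O(\e^{1/2})$ in every $L_q(\Omega)$. So \eqref{e:coer} yields
\begin{equation}\label{e:2s}
\bigl\|\,\|K_y-K_y^0\|_2+\|\nabla K_y-\Psi^\e\nabla K_y^0\|_2
 \bigr\|_{q,\Omega}\lesssim\e^{1/2}.
\end{equation}
Interpolation with \eqref{e:K1} gives~\eqref{e:K2}.

Let $e_n(y)$ be the random variable in~\eqref{e:K3}, and let
$e(y)=\|e_0(y)\|_{2,\Omega}$. By stationarity,
$\|e_n(y)\|_{2,\Omega}=e(y-x_n)$, so \eqref{e:2s} implies
$\alpha\sum_ne(x_n)^2\lesssim\e$. The function $e$ is Lipschitz
uniformly in $\e$, by the bounds for $\nabla_yK_y$. Hence
$\sup e\lesssim\e^{1/(d+2)}$. It remains to interpolate with the bound
$e_n(y)\lesssim X_n\abr{x_n-y}^{-m}$.
\end{proof}

Put $\beta=\beta_{\nu^2}$, and let $\phi$ be $\nabla K_0^0$ at
$z=\nu^2$. Both functions are real, and $\beta=\rho^{-1}$ on
$\Sigma_\nu$. We also write $\ell_n(x)=\abr{x-x_n}^{-m}$. The next lemma
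says that each cell acts on long waves as a dipole.

\begin{lem}\label{l:dip}
If $|z-\nu^2|\le\e$, then
\begin{gather}
|\partial_nW(x,y)|\lesssim\alpha X_nX_n^{(n)}\ell_n(x)\ell_n(y),
 \label{e:W1}\\
\|\partial_nW(x,y)+\alpha\,\phi(x_n-x)\cdot P_n\phi(x_n-y)\|_{4,\Omega}
 \lesssim\alpha\e^c\ell_n(x)\ell_n(y).\label{e:W2}
\end{gather}
The same holds for $\Delta_nW$, with $Y_n=\E_n[X_nX_n^{(n)}]$ in place
of $X_nX_n^{(n)}$ and $\hat P_n$ in place of $P_n$.
\end{lem}

\begin{proof}
The operators $\cA^\e$ and $S$ are real and symmetric, so the resolvent
identity gives
\[
\partial_nW(x,y)=-\alpha\fint_{\square_n}
 \nabla K_x^{(n)}\cdot(\partial_nA^\e)\nabla K_y.
\]
Now apply \eqref{e:K1}, \eqref{e:K3} and H\"older's inequality.
Replacing $z$ by $\nu^2$ in $K^0$ costs $O(\e)$. The last assertion
follows by taking $\E_n$.
\end{proof}

\begin{lem}\label{l:lln}
Let $\Xi_n$ be the product of an entry of $\hat P_n$ and an entry of
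$P_n$. If $|\varphi|+|\nabla\varphi|\le\abr{\cdot-x}^{-d-1}$ for
some $x$, then
\[
\Bigl\|\alpha\sum_n\varphi(x_n)\Xi_n-\E\Xi_0\int\varphi
 \Bigr\|_{2,\Omega}\lesssim\e^c.
\]
\end{lem}

\begin{proof}
It is enough to show that the covariance of $\Xi_0$ and $\Xi_n$ is
$O(\abr n^{-c})$. Take $z=0$ and points $y_1,\dots,y_d$ such that the
vectors $\nabla K_{y_j}^0(0)$ form a basis. By~\eqref{e:K3}, the columns
of $\Psi$ are within $O(\e^c)$, in $L_2(\Omega\times\square)$, of fixed
linear combinations of the fields $(\nabla K_{y_j})(\e\,\cdot)$. By
\eqref{e:coer} and~\eqref{e:K1}, changing all $\omega_n$ with
$|n|>\e^{-2}$ changes $K_{y_j}$ by $O(\e^m)$ in $H^1$.

Here $\e$ is arbitrary. So, for every $R\ge1$, the field $\Psi|_\square$
is within $O(R^{-c})$ of its conditional expectation given
$(\omega_n)_{|n|\le R}$. By interpolation this holds in
$L_8(\Omega;L_2(\square))$. Consequently $\Xi_0$ is within $O(R^{-c})$,
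in $L_2(\Omega)$, of a function of $\omega_0'$ and
$(\omega_n)_{|n|\le R}$. Taking $R=|n|/3$ finishes the proof.
\end{proof}

\subsection{A priori estimates}

Let $\Pi$ be the projection onto the frequencies in $B_{3\rho}$. For
small $\e$ this ball lies inside the Brillouin zone of $\e\Z^d$. By the
Gelfand transform, a bounded operator $\cT=\Pi\cT\Pi$ that commutes with
translations by $\e\Z^d$ is then a Fourier multiplier. In particular,
\[
1-\E W(z)=F_z(D).
\]
The symbol $F_z$ is holomorphic in $z$, and
$\overline{F_z}=F_{\bar z}$. By~\eqref{e:K2},
\begin{equation}\label{e:F}
\|F_z-F_z^0\|_{C^m}\lesssim\e^{1/4},\qquad
F_z^0=1-s\beta_z=\frac{\nu_0^2-z}{\nu_0^2+s^2-z}.
\end{equation}
We write $F^0=F_{\nu^2}^0$. This function vanishes exactly on
$\Sigma_\nu$, and its level sets near $\Sigma_\nu$ are ellipsoids.

If $\eta=\Im z>0$, then
$\Im(Wh,h)=\eta\|\cK h\|_2^2\ge\eta\rho^{-2}\|Wh\|_2^2$. Taking
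expectations and using Jensen's inequality, we get
\begin{equation}\label{e:ImF}
-\Im F_z\ge\eta\rho^{-2}|1-F_z|^2.
\end{equation}

Let $\e^{d+1}\le\eta\le\e$. We call a smooth function $\Phi$
\emph{$\eta$-admissible} if $\Im\Phi\le0$, $|\Phi|\gtrsim\eta$, and
$\|\Phi-F^0\|_{C^m}\lesssim\delta$ for every $m$. The examples we need
are
\begin{equation}\label{e:adm}
\Phi=F_z(\cdot+p')-\varrho,
\end{equation}
where $\Im z=\eta$, $|z-\nu^2|+|p'|\le\e$, $\Im\varrho\ge0$ and
$\|\varrho\|_{C^m}\lesssim\delta$. Here the lower bound follows from
\eqref{e:ImF} where $|1-F_z|\ge1/2$, and it is obvious elsewhere.

\begin{lem}\label{l:sym}
If $\Phi$ is $\eta$-admissible, then
\begin{equation}\label{e:log}
\int_{B_{3\rho}}|\Phi|^{-1}\,d\xi
 +\bigl\||\Phi|^{-1/2}(D)\Pi\bigr\|_{2\to6}^2\lesssim|\log\e|,
\end{equation}
and for $\varphi\in C_0^1(B_{3\rho})$
\begin{equation}\label{e:lap}
\Bigl|\int\frac\varphi\Phi\,d\xi-\int\frac\varphi{F^0-i0}\,d\xi\Bigr|
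 \lesssim\delta\|\varphi\|_{C^1}.
\end{equation}
\end{lem}

\begin{proof}
Away from $\Sigma_\nu$ the function $|\Phi|$ is bounded below, so only a
small fixed neighborhood of $\Sigma_\nu$ matters. This neighborhood is
foliated by the surfaces $\Sigma^t=\{\Re\Phi=t\}$, $|t|\le t_0$. They
are smoothly close to ellipsoids, and $|\Phi|\gtrsim|t|+\eta$ on
$\Sigma^t$. The coarea formula gives the bound for the integral
in~\eqref{e:log}. By~\eqref{e:ST}, the contribution of the neighborhood
to $\||\Phi|^{-1/2}(D)h\|_6$ is at most a constant times
\[
\int_{-t_0}^{t_0}(|t|+\eta)^{-1/2}\|\hat h\|_{L_2(\Sigma^t)}\,dt
 \lesssim|\log\eta|^{1/2}\|h\|_2.
\]

For \eqref{e:lap}, assume that $\varphi$ is supported near $\Sigma_\nu$
and use polar coordinates. We have $\partial_r\Re\Phi\gtrsim1$ there,
and
\[
\int\frac\varphi\Phi\,r^{d-1}dr
 =-\int\partial_r\Bigl(\frac{\varphi r^{d-1}}{\partial_r\Phi}\Bigr)
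 \log\Phi\,dr,\qquad\arg\Phi\in[-\pi,0].
\]
The same formula holds for $F^0-i0$. The first factors in the two
integrands differ by $O(\delta)\|\varphi\|_{C^1}$. The logarithms differ
by $O(\delta/|F^0|)$ outside an interval of length $O(\delta)$, and on
this interval each has $L_1$-norm $O(\delta|\log\delta|)$. This
proves~\eqref{e:lap}, with a new $\delta$.
\end{proof}

The next lemma transfers \eqref{e:log} to the random operator. It plays
the part of the $\ell^p\to\ell^q$ bounds in~\cite{BDH}. Put
$L=\e^{-d-1}$.

\begin{lem}\label{l:apr}
For $j=1,2$ and every ball $B$ of radius $L$,
\[
\|1_B\Gamma(z_j)1_B\|_{6/5\to6}\prec1,\qquad
\|\Gamma(z_j)1_B\|_{6/5\to2}+\|1_B\Gamma(z_j)\|_{2\to6}
 \prec\alpha^{-1/2}.
\]
\end{lem}

\begin{proof}
To simplify notation, let $B=B_L$. We first prove the first bound at the
point $z_0=\Re z_j+i\eta_0$, where $\eta_0=M\alpha$. At this point put
$F=F_{z_0}$ and
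\[
\cY=|F|^{-1/2}(D)\Pi,\qquad V=W-\E W,\qquad
V_L=\sum_{|x_n|\le2L}\Delta_nW.
\]
We apply \eqref{e:PX} to $d_n=\cY(\Delta_nW)\cY$. We have
$\sum d_n^*d_n=\cY\cT\cY$, where
$\cT=\sum(\Delta_nW)^*\cY^2\Delta_nW$. By~\eqref{e:log}, the kernel of
$\cY^2$ is $O(|\log\e|)$. So Lemma~\ref{l:dip} gives
\[
|\cT(x,y)|\lesssim\alpha^2|\log\e|\,Y_*^2
 \sum_{|x_n|\le2L}\ell_n(x)\ell_n(y),\qquad Y_*=\max_{|x_n|\le2L}Y_n.
\]
Hence $\|\cT\|$ and $L^{-d}\Tr\cT$ are $O(\alpha|\log\e|Y_*^2)$. Also
$\|\cY\|^2\lesssim\eta_0^{-1}$, and $\E Y_*^{2m}\lesssim(L/\e)^d$. The
sum $\sum d_nd_n^*$ is treated in the same way. Since
$\Tr(\cY\cT\cY)^m\le\|\cY\|^{2m}\|\cT\|^{m-1}\Tr\cT$, we obtain
\[
\E\|\cY V_L\cY\|^{2m}\lesssim\e^{-a}(M^{-1}|\log\e|)^m.
\]
Thus $\|\cY V_L\cY\|\le1/2$ outside an event of negligible probability.
That event is harmless, because
$\|\Gamma\|_{6/5\to6}\lesssim\eta_0^{-1}$ always. Outside it,
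\[
\cG_L:=(F(D)-V_L)^{-1}\Pi
 =\cY\bigl((F/|F|)(D)-\cY V_L\cY\bigr)^{-1}\cY,
\]
and the middle factor has norm at most $2$. By \eqref{e:log} and
duality, $\|\cG_L\|_{6/5\to6}\lesssim|\log\e|$ and
$\|\cG_L\|_{6/5\to2}\lesssim\e^{-a}$. By~\eqref{e:id},
\[
\Gamma=\cG\Pi-\Pi=\cG_L-\Pi+\cG(V-V_L)\cG_L.
\]
Finally, \eqref{e:mart}, \eqref{e:CT} and Lemma~\ref{l:dip} show that
\[
\|1_B\cG(V-V_L)\|_{2\to\infty}
 \lesssim\e^{-a}\sum_{|x_n|>2L}Y_n\abr{\eta_0x_n}^{-m}.
\]
This is negligible, since $\eta_0L\ge\e^{-1}$. The first bound is proved
at $z_0$.

Now let $\eta=\Im z_j$. For real $t$,
\[
\Bigl|\frac1{t-z_j}-\frac1{t-z_0}\Bigr|
 \le\frac{\eta_0}\eta\,\Im\frac1{t-z_0}.
\]
By the spectral theorem and Cauchy's inequality,
\[
|((\Gamma(z_j)-\Gamma(z_0))h,h')|\le\frac{\eta_0}\eta\,
 |(\Gamma(z_0)h,h)|^{1/2}|(\Gamma(z_0)h',h')|^{1/2}.
\]
As $\eta_0/\eta\lesssim M^2$, the first bound holds at $z_j$. The others
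follow from it by duality and the inequality
\begin{equation}\label{e:ward}
\max\{\|\Gamma h\|_2^2,\|\Gamma^*h\|_2^2\}\le\rho^2\|GSh\|_2^2
 =\rho^2\eta^{-1}\Im(\Gamma h,h),
\end{equation}
in which all operators are taken at $z_j$.
\end{proof}

\subsection{The operator and its adjoint}

From now on $W$, $\Gamma$, $\cG$ and $F$ without an argument are taken
at $z_1$. For the adjoint problem we put
\[
W^+=e^{-ip\cdot x}W(z_2)^*e^{ip\cdot x},
\]
and we define $\Gamma^+$ and $\cG^+$ likewise. Then $1-\E W^+$ has the
symbol $F^+=F_{\bar z_2}(\cdot+p)$. Lemma~\ref{l:dip} holds for $W^+$
with the same dipole, because $W(z_2)^*=W(\bar z_2)$ and
$|e^{-ip\cdot(x-y)}-1|\le\e|x-y|$.

Let $b=\beta(\cdot+p)\beta$ and $\Theta=\alpha\cG^+b(D)\cG$. By the
usual formula for the inverse of a triangular matrix, $\Theta$ is an
entry of a single resolvent:
\begin{equation}\label{e:block}
\bG=\begin{pmatrix}\cG^+&\Theta\\0&\cG\end{pmatrix}
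 =\begin{pmatrix}1-W^+&-\alpha b(D)\\0&1-W\end{pmatrix}^{-1}.
\end{equation}
Put $\bGa=\bG-1$ and $\bW=\operatorname{diag}(W^+,W)$. Then
$\bGa=\Pi\bGa\Pi$ and
\begin{equation}\label{e:dG}
\partial_n\bG=\bG^{(n)}(\partial_n\bW)\bG.
\end{equation}
The bound $\|G(z)\|\le|\Im z|^{-1}$ and \eqref{e:CT} give the non-random
estimates
\begin{equation}\label{e:det}
\|\bG\|\lesssim M^2\alpha^{-1},\qquad
|\bGa(x,y)|\lesssim\e^{-a}\abr{\alpha M^{-1}(x-y)}^{-m}.
\end{equation}

\begin{lem}\label{l:conc}
Uniformly in $x$ and $y$,
\[
|\bGa(x,y)|\prec1,\qquad\|\bGa(\cdot,y)\|_2\prec\alpha^{-1/2},\qquad
\|\bGa(x,y)-\E\bGa(x,y)\|_{4,\Omega}\lesssim\delta.
\]
\end{lem}

\begin{proof}
Let $\psi_y$ be the kernel of a multiplier whose symbol is in
$C_0^\infty$ and equals $1$ on $B_{3\rho}$. Then
$\bGa(\cdot,y)=\bGa\psi_y$. Outside $B=B_L(y)$, both $\psi_y$ and
$\bGa(\cdot,y)$ are negligible in every $L_q(\R^d)$, the latter
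by~\eqref{e:det}. We claim that
\begin{equation}\label{e:col}
\|\bGa(\cdot,y)\|_6\prec1,\qquad\|\bGa(\cdot,y)\|_2\prec\alpha^{-1/2}.
\end{equation}
For the diagonal entries this follows from Lemma~\ref{l:apr}. For
$\Theta$, put $h=b(D)\cG\psi_y$, so that
$\|h\|_6\lesssim\|h\|_2\prec\alpha^{-1/2}$ and
$\Theta\psi_y=\alpha(h+\Gamma^+h)$. Now use
$\|1_B\Gamma^+\|_{2\to6}\prec\alpha^{-1/2}$ and
$\|\Gamma^+\|\lesssim M/\alpha$. This proves~\eqref{e:col}.

By the inequalities of Bernstein and H\"older, \eqref{e:col} implies
\[
|\bGa(x,y)|\prec1,\qquad
\|\bGa(\cdot,y)\|_4^4\le\|\bGa(\cdot,y)\|_2\|\bGa(\cdot,y)\|_6^3
 \prec\alpha^{-1/2}.
\]
Passing to adjoints, we get the same bounds for $\bGa(x,\cdot)$.

Put
\[
H_n=\ell_n(y)+\int\ell_n(y')|\bGa(y',y)|\,dy',\qquad
\tilde H_n=\ell_n(x)+\int|\bGa(x,x')|\ell_n(x')\,dx'.
\]
By \eqref{e:dG} and~\eqref{e:W1},
$|\partial_n\bGa(x,y)|\lesssim\alpha(X_n\tilde H_n)^{(n)}X_nH_n$. Hence,
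by~\eqref{e:mart},
\[
\Var\bGa(x,y)\lesssim\alpha^2\sum_n\E\bigl[X_n^4(H_n^4+\tilde H_n^4)
 \bigr].
\]
The contribution of the events $\{X_n>M\}$ is negligible,
by~\eqref{e:det}. H\"older's inequality gives
$\alpha\sum_nH_n^4\lesssim1+\|\bGa(\cdot,y)\|_4^4\prec\alpha^{-1/2}$,
and the same holds for $\tilde H_n$. So
$\Var\bGa(x,y)\prec\alpha^{1/2}$. Interpolation with
$|\bGa(x,y)|\prec1$ completes the proof.
\end{proof}

The operator $\E\bG$ is a Fourier multiplier. We denote its symbol by
\[
\mathbf g=\begin{pmatrix}g^+&\theta\\0&g\end{pmatrix}.
\]
Since $\Im\Gamma(z_j)\ge0$, we have $\Im g\ge0$ and $\Im g^+\le0$. For a
function $h$ put
\[
\cQ h(\xi)=(2\pi)^{-d}\beta(\xi)^2
 \int Q(\xi,\xi')\beta(\xi')^2h(\xi')\,d\xi'.
\]
Because $|\E\bGa(x,y)|\prec1$, each of $\cQ g$, $\cQ g^+$ and
$\cQ\theta$ is $\beta^2$ times a quadratic polynomial with coefficients
$\prec1$. Define
\[
\Phi=F-\alpha\cQ g,\qquad\Phi^+=F^+-\alpha\cQ g^+.
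\]
The functions $\Phi$ and $\overline{\Phi^+}$ are of the
form~\eqref{e:adm}, so they are $\alpha M^{-1}$-admissible.

\begin{lem}\label{l:closed}
Uniformly in $\xi$,
\begin{equation}\label{e:closed}
\Phi g=1+O(\delta),\qquad\Phi^+g^+=1+O(\delta),\qquad
\Phi^+\theta=\alpha(b+\cQ\theta)g+O(\delta).
\end{equation}
\end{lem}

\begin{proof}
The operator $\bG^{(n)}$ does not depend on $\omega_n$, so
$\E[(\Delta_n\bW)\bG^{(n)}]=0$. By \eqref{e:mart} and~\eqref{e:dG},
\[
\E[(\bW-\E\bW)\bG]=\E[\mathbf Z\bG],\qquad
\mathbf Z=\sum_n(\Delta_n\bW)\bG^{(n)}(\partial_n\bW).
\]
By Lemma~\ref{l:dip}, the series converge absolutely when tested against
Schwartz functions. Let $\mathbf R=\mathbf Z-\alpha(\cQ\mathbf g)(D)$.
Then \eqref{e:block} gives
\[
\begin{pmatrix}\Phi^+&-\alpha(b+\cQ\theta)\\0&\Phi\end{pmatrix}(D)\,
 \mathbf g(D)=1+\E[\mathbf R\bG].
\]
We shall prove that
\begin{equation}\label{e:R}
\|\mathbf R(x,y)\|_{2,\Omega}\lesssim\alpha\delta\abr{x-y}^{-d-1}.
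\end{equation}
This suffices. Indeed, for non-random $h'$ it implies
$\E\|\mathbf R^*h'\|_2\lesssim\alpha\delta\|h'\|_2$, by the inequalities
of Minkowski and Young. Together with \eqref{e:det}, this gives
$\|\E[\mathbf R\bG]\|\lesssim\delta$, and \eqref{e:closed} follows.

We make three replacements in $\mathbf Z$. Since
$\alpha\sum_n\ell_n(x)\ell_n(y)\lesssim\abr{x-y}^{-m}$, each of them
will produce an error of the size allowed in~\eqref{e:R}.

First, replace $\bG^{(n)}$ by $\E\bG$. Here we use \eqref{e:W1},
Lemma~\ref{l:conc} and H\"older's inequality with exponents $8$, $4$,
$8$.

Second, replace $\Delta_n\bW$ and $\partial_n\bW$ by the dipoles
from~\eqref{e:W2}, using $|\E\bGa|\prec1$. The kernel becomes
\[
\alpha^2\sum_n\sum_{j,l}\bigl(\hat P_n\phi(x_n-x)\bigr)_j\,
 \mathbf H_{jl}\,\bigl(P_n\phi(x_n-y)\bigr)_l,
\]
where, entry by entry,
\[
\mathbf H_{jl}=\bigl(\mathbf g(D)\phi_l(x_n-\cdot),\phi_j(x_n-\cdot)
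 \bigr)=(2\pi)^{-d}\int\mathbf g\,\beta^2\xi_j\xi_l\,d\xi.
\]
The matrices $\mathbf H_{jl}$ are non-random, independent of $n$ and
$\prec1$.

Third, apply Lemma~\ref{l:lln} to the functions
$\phi_i(\cdot-x)\phi_{i'}(\cdot-y)$. We have
$\E[(\hat P_0)_{ji}(P_0)_{li'}]=\E[(\hat P_0)_{ji}(\hat P_0)_{li'}]$,
and $\int\phi_i(x'-x)\phi_{i'}(x'-y)\,dx'$ is the kernel of the
multiplier $\beta^2\xi_i\xi_{i'}$. We arrive at the multiplier with
symbol
\[
\alpha\beta(\xi)^2\sum_{j,l}\E[(\hat P_0\xi)_j(\hat P_0\xi)_l]\,
 \mathbf H_{jl}=\alpha\cQ\mathbf g(\xi).
\]
This proves~\eqref{e:R}.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{t:res}]
Since $Sf=\rho f$, the bound $\|U_j\|_2^2\prec\alpha^{-1}$ follows from
\eqref{e:ward} and Lemma~\ref{l:conc}. Moreover, by~\eqref{e:id},
$U_j=\rho^{-1}\cK(z_j)h_j$, where $h_j=\cG(z_j)f$ and
$\|h_j\|_2^2\prec\alpha^{-1}$.

We begin by replacing $\cK(z_j)$ with $\beta(D)$. Let
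$\tau(y)=\|\abr{\cdot-y}^{d+1}(K_y-K_y^0)\|_2$. The inner product of
$K_y-K_y^0$ and $K_{y'}-K_{y'}^0$ is
$O(\tau(y)\tau(y')\abr{y-y'}^{-d-1})$, so
\[
\|(\cK(z_j)-\beta_{z_j}(D))h_j\|_2^2\lesssim\int\tau^2|h_j|^2\,dy.
\]
By \eqref{e:K2} and~\eqref{e:CT}, the set where $\tau>M\e^{1/4}$
contributes a negligible amount. So the integral is
$\prec\e^{1/2}\alpha^{-1}$. Also $\beta_{z_j}-\beta=O(\e)$. Up to errors
that are $O(\delta)$ in $L_1(\Omega)$, we thus have
\begin{equation}\label{e:red}
\alpha(e^{ip\cdot x}U_1,U_2)\approx\rho^{-2}(e^{ip\cdot x}\Theta f,f)
 \approx\rho^{-2}\E(\Theta f,f)=\rho^{-2}\int\theta|\hat f|^2\,d\xi.
\end{equation}
The second step uses Lemma~\ref{l:conc} and the rapid decay of $f$.

It remains to find $\theta$. In what follows, $\varphi$ is any function
in $C_0^1(B_{3\rho})$ with $\|\varphi\|_{C^1}\prec1$. On $\Sigma_\nu$ we
have
\begin{equation}\label{e:shell}
\nabla F^0=2\rho^{-2}A^0\xi=2\nu\rho^{-2}\vv,\qquad
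\partial_zF_z^0|_{z=\nu^2}=-\rho^{-2}.
\end{equation}
Applying \eqref{e:lap} to $\Phi$ and $\overline{\Phi^+}$, we obtain
\begin{equation}\label{e:jump}
\int\Bigl(\frac1\Phi-\frac1{\Phi^+}\Bigr)\varphi\,d\xi
 =2\pi i\rho^2\int_{\Sigma_\nu}\varphi\,d\sigma_\nu+O(\delta).
\end{equation}
By \eqref{e:closed} and~\eqref{e:log}, the same formula holds for
$\int(g-g^+)\varphi\,d\xi$. Hence
\begin{equation}\label{e:loss}
\cQ(g-g^+)=2i\nu\rho^{-2}\gamma+O(\delta)\qquad\text{on }\Sigma_\nu.
\end{equation}

Consider the function
\[
\Upsilon=\alpha^{-1}(\Phi^+-\Phi)
 =\alpha^{-1}\bigl(F_{\bar z_2}(\cdot+p)-F_{z_1}\bigr)+\cQ(g-g^+).
\]
By Cauchy's estimates, \eqref{e:F} also holds for the derivatives in $z$
near $\nu^2$. So $\|\Upsilon\|_{C^1}\prec1$. By \eqref{e:zz},
\eqref{e:shell} and~\eqref{e:loss}, we have
$\Upsilon=\Upsilon^0+O(\delta)$ on $\Sigma_\nu$, where
\[
\Upsilon^0=2i\nu\rho^{-2}(\mu-ik\cdot\vv+\gamma).
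\]
We extend $\Upsilon^0$ off $\Sigma_\nu$ as a polynomial, writing
$\vv=\nu^{-1}A^0\xi$ and keeping $\nu$ fixed in the formula
for $\gamma$. Then $|\Upsilon^0|\gtrsim\Re\mu=M^{-1}$ everywhere. In
$B_{3\rho}$, the distance to $\Sigma_\nu$ is $O(|F^0|)$, and hence
$O(|\Phi|+\delta)$. Therefore
$|\Upsilon-\Upsilon^0|\lesssim\delta+M^a|\Phi|$. Since
$\alpha/|\Phi|\lesssim M$, it follows that, in $B_{3\rho}$,
\[
\frac\alpha{\Phi\Phi^+}
 -\frac1{\Upsilon^0}\Bigl(\frac1\Phi-\frac1{\Phi^+}\Bigr)
 =\frac{\alpha(\Upsilon^0-\Upsilon)}{\Upsilon^0\Phi\Phi^+}
 =\frac{O(\delta)}{|\Phi^+|}.
\]
On the other hand, \eqref{e:closed} gives
\[
\theta=\frac{\alpha(b+\cQ\theta)}{\Phi\Phi^+}+\frac{O(\delta)}{|\Phi^+|}.
\]
Combining the last two formulas with \eqref{e:log} and~\eqref{e:jump},
we find that
\begin{equation}\label{e:theta}
\int\theta\varphi\,d\xi=\frac{\pi\rho^2}\nu\int_{\Sigma_\nu}
 \chi\varphi\,d\sigma_\nu+O(\delta),\qquad
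\chi=\frac{\rho^2(b+\cQ\theta)}{\mu-ik\cdot\vv+\gamma}.
\end{equation}

Now use \eqref{e:theta} to compute $\cQ\theta$ in the definition
of $\chi$. On $\Sigma_\nu$ we have $\beta=\rho^{-1}$ and
$\rho^2b=1+O(\delta)$. Therefore
\[
(\mu-ik\cdot\vv+\gamma)\chi=1+\frac\pi{(2\pi)^d\nu}\int_{\Sigma_\nu}
 Q(\cdot,\xi')\chi(\xi')\,d\sigma_\nu(\xi')+O(\delta).
\]
In other words, $(\mu-ik\cdot\vv-\cL)\chi=1+O(\delta)$ in
$C(\Sigma_\nu)$. The inverse of this operator has norm at most
$(\Re\mu)^{-1}=M$. So $\chi=(\mu-ik\cdot\vv-\cL)^{-1}1+O(\delta)$. The
theorem follows from \eqref{e:red} and from \eqref{e:theta} with
$\varphi=|\hat f|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:kin}]
In this proof, errors $O(\delta)$ are measured in $L_1(\Omega)$. We
define $\zeta_j$ and $U_j$ by~\eqref{e:par} for all real $\nu$. Then
$U_j=\int_0^\infty e^{i\zeta_jt}u\,dt$, and the corresponding transform
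of $\partial_tu$ is $-i\zeta_jU_j$. Put
\[
\mathcal I(\nu)=\zeta_1\bar\zeta_2(e^{ip\cdot x}U_1,U_2)
 +(e^{ip\cdot x}A^\e\nabla U_1,\nabla U_2).
\]
This function is even, because $u$ is real. By Plancherel's theorem,
\[
\int_0^\infty e^{-\mu T}h^\e(T,k)\,dT
 =\frac\alpha\pi\int_0^\infty\mathcal I(\nu)\,d\nu.
\]

Let $\nu\in J$. Then
$\|\nabla U_j\|_2\lesssim1+\|U_j\|_2\prec\alpha^{-1/2}$. Testing the
equation for $U_1$ with $e^{-ip\cdot x}U_2$, we get
$\alpha\mathcal I(\nu)=2\nu^2\alpha(e^{ip\cdot x}U_1,U_2)+O(\delta)$.
Recall that $d\xi=2\nu\,d\sigma_\nu\,d\nu$. For every interval
$J'\subset J$ that contains $\nu_0(\operatorname{supp}\hat f)$,
Theorem~\ref{t:res} now yields
\begin{equation}\label{e:J}
\frac\alpha\pi\int_{J'}\mathcal I\,d\nu
 =\int_0^\infty e^{-\mu T}h^0(T,k)\,dT+O(\delta).
\end{equation}

The remaining frequencies are controlled by conservation of energy. Let
$\mathcal I_0\ge0$ be the function $\mathcal I$ for $\mu=M^{-1}$ and
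$k=0$, and take $J'$ in the interior of $J$. As
$h^\e(T,0)=h^0(T,0)=\|f\|_2^2$, formula \eqref{e:J} shows that the
integral of $\alpha\mathcal I_0$ over $(0,\infty)\setminus J'$ is
$O(\delta)$. For general $\mu$ and $k$, Cauchy's inequality gives
\[
2|\mathcal I(\nu)|\le\mathcal I_0(\nu-\tfrac12\alpha\Im\mu)
 +\mathcal I_0(\nu+\tfrac12\alpha\Im\mu).
\]
So the integral of $\alpha|\mathcal I|$ over $(0,\infty)\setminus J$ is
$O(\delta)$ as well. We have proved that
\begin{equation}\label{e:laplace}
\E\Bigl|\int_0^\infty e^{-\mu T}(h^\e-h^0)(T,k)\,dT\Bigr|\lesssim\delta,
 \qquad\Re\mu=M^{-1},\quad|\mu|\le M.
\end{equation}

Finally, we invert the Laplace transform. Both $h^\e$ and $h^0$ are
bounded by $\|f\|_2^2$ and are Lipschitz in $T$ with constant $O(|k|)$.
For $h^\e$ this follows from
$\partial_t\cE^\e=2\Div(\partial_tu\,A^\e\nabla u)$, and for $h^0$ from
$\cL1=0$. Let
\[
\mathsf r(T)=e^{-T/M}(h^\e-h^0)(T,k)\quad\text{for }T\ge0,\qquad
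\mathsf r(T)=0\quad\text{for }T<0.
\]
This function is Lipschitz with constant $O(1+|k|)$, apart from a jump
of size $O(\alpha|k|)$ at zero. Choose a Schwartz function $\psi$ on
$\R$ with $\int\psi=1$ and with $\hat\psi$ supported in $[-1/2,1/2]$.
Put $\psi_M=M\psi(M\,\cdot)$. Then
$|\mathsf r-\mathsf r*\psi_M|\lesssim(1+|k|)/M$, while
$\E|\mathsf r*\psi_M(T)|\lesssim M\delta$ by~\eqref{e:laplace}. Hence,
for $T,|k|\le M^{1/2}=\e^{-\kappa}$,
\[
\E|h^\e(T,k)-h^0(T,k)|\lesssim\e^\kappa+M^a\e^c.
\]
The exponents $a$ and $c$ depend only on $d$. It remains to take
$\kappa$ so small that $(2a+1)\kappa\le c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:diff}]
The map $f\mapsto\cE^\e(t,\cdot)$ from $L_2$ to $L_1$ is Lipschitz on
bounded sets, uniformly in $\e$, $t$ and $\omega$. So we may assume that
$f$ is as in Theorem~\ref{t:kin}.

We use the classical Hilbert expansion. Fix $k$ and $\nu$, and let $\DD$
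be the value of the diffusion matrix on $\Sigma_\nu$. The operator $\cL$
on $C(\Sigma_\nu)$ is the sum of the invertible operator $-\gamma$ and
an operator of finite rank, so it is Fredholm of index zero. Its kernel
consists of constants. Indeed, $\cL\varphi=0$ implies
$\iint Q|\varphi(\xi)-\varphi(\xi')|^2\,d\sigma_\nu\,d\sigma_\nu=0$, and
$Q>0$ almost everywhere, since $Q$ is a non-zero analytic function on
the connected manifold $\Sigma_\nu\times\Sigma_\nu$. Hence the range of
$\cL$ consists of all functions with zero mean.

Put $\varphi_1=ik\cdot\vv/\gamma$. This function is odd and $Q$ is even,
so $\cL\varphi_1=-ik\cdot\vv$. By the definition of $\DD$, there is a
$\varphi_2$ with $\cL\varphi_2=(k\cdot\vv)^2/\gamma-k\cdot\DD k$. The
function $\varphi_T=1+T^{-1/2}\varphi_1+T^{-1}\varphi_2$ satisfies
\[
T(\cL+iT^{-1/2}k\cdot\vv)\varphi_T=-(k\cdot\DD k)\varphi_T+O(T^{-1/2}).
\]
By Duhamel's formula and contractivity,
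$e^{T(\cL+iT^{-1/2}k\cdot\vv)}1\to e^{-k\cdot\DD k}$ on $\Sigma_\nu$.
Dominated convergence and Theorem~\ref{t:kin} now give \eqref{i:2} in
$L_1(\Omega)$ for each $k$.

By Fourier inversion, the assertion holds for Schwartz functions
$\varphi$, and hence for continuous functions vanishing at infinity. All
the measures involved, including the limit, have mass $\|f\|_2^2$. So it
holds for all bounded continuous functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:eig}]
Let $\mathcal C$ be a multiplier whose symbol is radial, lies in
$C_0^\infty$, takes values in $[0,1]$ and equals $1$ on
$B_{2/\vartheta}$. Denote its kernel by $f(x-y)$, and put
$\cT=\mathcal C1_{B_r}\mathcal C$. An eigenfunction $\psi$ as in the
theorem satisfies $\|\nabla\psi\|_2\le1$. Hence
$\|\psi-\mathcal C\psi\|_2\le\vartheta/2$ and
$(\cT\psi,\psi)\ge\vartheta^2/4$.

Let $C_t=\cos(t\sqrt{\cA^\e})$, and let $\mathsf E$ be the spectral
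measure of $\sqrt{\cA^\e}$. Then
\[
\Tr(\cT C_t\cT C_t)=\iint\cos t\nu\,\cos t\nu'\,d\varrho(\nu,\nu'),
\]
where the positive measure $\varrho$ is given by
$\varrho(I\times I')=\|\mathsf E(I)\cT\mathsf E(I')\|_{\mathrm{HS}}^2$.
Put $t_*=\e^{-d-\kappa}$ and
\[
\mathfrak N=32\vartheta^{-4}\int_{-1}^1(1-|\tau|)
 \Tr(\cT C_{\tau t_*}\cT C_{\tau t_*})\,d\tau.
\]
The weight $(1-|\tau|)_+$ has integral $1$ and a non-negative Fourier
transform. So the last integral is at least half the $\varrho$-measure
of the diagonal. That measure is at least
$\sum_j(\cT\psi_j,\psi_j)^2$ for any orthonormal eigenfunctions
$\psi_j$. Thus $\mathfrak N$ is a bound of the required kind.

On the other hand,
\[
\Tr(\cT C_t\cT C_t)
 =\int_{B_r}\|1_{B_r}\mathcal CC_tf(\cdot-y)\|_2^2\,dy.
\]
Here $C_tf(\cdot-y)$ is $\partial_tu$ for the initial velocity
$f(\cdot-y)$. The integrand is bounded by $\|f\|_2^2$. Up to $o(1)$, it
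is also bounded by the energy of this solution in $B_{3r}(y)$. Let
$t=\tau t_*$ with $\tau\ne0$ fixed. Then the expectation of this energy
tends to zero by Theorem~\ref{t:diff}, because $r=o(\e^{-d-\kappa/2})$
and the limit measure has no atoms. The convergence is uniform in $y$,
since by stationarity we may assume that $y\in\e\square$. Dominated
convergence in $\tau$ gives $\E\mathfrak N=o(r^d)$.
\end{proof}

\end{document}
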